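\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of the energy identity for Einstein metrics]{Rotating Ricci flat 5-manifolds and the failure of the energy identity for Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

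\begin{abstract}
The curvature energy lost along a noncollapsed sequence of Einstein 4-manifolds is carried by finitely many Ricci flat ALE spaces. For Yang--Mills connections and harmonic maps such an energy identity persists above the critical dimension. We show that for Einstein metrics it fails in every dimension $n\geq5$, already for complete Ricci flat manifolds.

The counterexample is the blow-down of a Ricci flat 5-manifold which is invariant under a screw motion and asymptotic to $\R\times\R^4/\Gamma$, but is not a product. Its slices consist of a ring of Gibbons--Hawking centres around an Atiyah--Hitchin manifold of the opposite orientation. Its energy per unit length exceeds the Gauss--Bonnet value by an amount which tends to $256\pi$ as the number of centres grows.
\end{abstract}

\maketitle

\section{Introduction}

If $Y$ is a Ricci flat ALE 4-manifold asymptotic to $\R^4/\Gamma$, then the Gauss--Bonnet formula determines its curvature energy:
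$$\int_Y|\Rm|^2\vol=32\pi^2\Big(\chi(Y)-\frac1{|\Gamma|}\Big).$$
Such spaces account for all the energy that disappears when a noncollapsed sequence of Einstein 4-manifolds degenerates \cite{Anderson,BKN,Bando,AC}. The limit is an orbifold, and the energy lost at a singular point with group $\Gamma$ is the total energy of a finite tree of Ricci flat ALE orbifolds. The orbifold terms cancel along the tree, so this total lies in $32\pi^2(\Z-1/|\Gamma|)$.

Now let $(M_i,g_i,z_i)$ be complete Einstein manifolds of dimension $n\geq5$, with bounded Einstein constants and $\vol B_1(z_i)\geq v>0$. Cheeger and Naber \cite{CN} proved that a Gromov--Hausdorff limit is smooth outside a closed set of codimension four. Jiang and Naber \cite{JN} proved that this singular set is rectifiable, that almost all of its points have a tangent cone $\R^{n-4}\times\R^4/\Gamma$, and that the measures $|\Rm_{g_i}|^2\vol_{g_i}$ are locally bounded. A subsequence of these measures converges. The part of the limit which lies on the singular set is the \textit{defect measure}.

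Call a non-flat Ricci flat ALE 4-orbifold $Y$ a \textit{bubble} at a singular point $z$, if $\R^{n-4}\times Y$ is a limit of rescalings of the $M_i$ at points converging to $z$. The \textit{energy identity} asserts that at $\mc H^{n-4}$-almost every singular point the density of the defect measure is a finite sum of energies of bubbles. Naber and Valtorta proved the corresponding statement for stationary Yang--Mills connections \cite{NV1} and for stationary harmonic maps \cite{NV2}. For Einstein metrics the problem has, to our knowledge, remained open. (The conjecture of the same name in \cite{Naber} concerns scalar curvature and is a different statement.) We show that the answer is negative.

\begin{mainthm}\label{thm:failure}
For every $n\geq5$ there is a noncollapsed sequence of complete Ricci flat $n$-manifolds converging to a flat cone $\R^{n-4}\times\R^4/\Gamma$ with the following properties.
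\begin{enumerate}
\item The measures $|\Rm|^2\vol$ converge to $e\,\mc H^{n-4}|_{\R^{n-4}\times\{0\}}$ for a constant $e>0$.
\item Every pointed limit of rescalings of the sequence which splits off $\R^{n-4}$ is flat. In particular there are no bubbles.
\item The density $e$ does not lie in $32\pi^2(\Z-1/|\Gamma|)$.
\end{enumerate}
\end{mainthm}

By (3), the density is not even numerically the energy of a bubble tree resolving $\R^4/\Gamma$. The manifolds are noncompact, and we make no claim about closed Einstein manifolds. They are obtained by blowing down a single space.

\begin{mainthm}\label{thm:existence}
Let $N$ be a sufficiently large even integer and let $\Gamma\subset\SU(2)$ be the binary dihedral group of order $2N+8$. There are a 4-manifold $X$ with $\chi(X)=N/2+1$ and a complete Ricci flat metric $G$ on $M=\R\times X$ such that:
\begin{enumerate}
\item The translations of the coordinate $y\in\R$ are isometries.
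\item Outside a compact subset of $X$, there is an identification of $M$ with $\R\times(\R^4\setminus\text{ball})/\Gamma$ which preserves $y$ and turns the translations into screw motions. If $r$ denotes the distance from the axis, then $|\nabla^j(G-g_{\mathrm{eucl}})|\leq C_Nr^{-1-j}$ for $j\leq2$.
\item There is no nonzero parallel 1-form on $(M,G)$. In particular $(M,G)$ does not split off a line.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:energy}
As $N\to\infty$, the energy per unit length of these metrics satisfies
$$e:=\int_{[0,1]\times X}|\Rm_G|^2\vol_G=32\pi^2\Big(\chi(X)-\frac1{|\Gamma|}+\frac8\pi+o(1)\Big).$$
\end{mainthm}

The following mechanical picture explains the construction, but is not used in the proofs. The Einstein equation for $dy^2+g_y$ describes a motion in the space of metrics whose potential energy is the total scalar curvature. Place $N$ Gibbons--Hawking centres on a circle of radius $t$, divide by an involution, and glue in an Atiyah--Hitchin manifold at the origin with the \textit{opposite} orientation. Since the Atiyah--Hitchin metric has negative mass, the result has positive total scalar curvature, approximately $32\pi t/N$ in our normalization. This potential pulls the ring inwards. If the ring rotates with angular velocity $\lambda$, the kinetic energy is approximately $8\pi\lambda^2t^2$. Hence there should be a circular orbit with $t=1$ and $\lambda^2\approx2/N$.

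The proof rests on an \textit{approximate potential}, that is a function $u$ of constant Laplacian which is asymptotic to half the squared radius. The vector field $J\nabla u$ generates the rotation of the ring. The tensor $g-\Hess u$ describes its dilation, and it spans the only obstruction compatible with the symmetries. Sections \ref{sec:ring} and \ref{sec:approx} construct an approximate solution. Section \ref{sec:linear} inverts the linearized equation modulo the obstruction, with a loss of only a small power of $N$; this is the main technical step. In section \ref{sec:nonlinear} the obstruction is removed by the choice of $\lambda$. The three theorems are proven in section \ref{sec:proofs}.

Approximate potentials on Ricci flat ALE 4-manifolds, and the identity expressing $\int|g-\Hess u|^2$ as a boundary term, are due to Biquard and Hein \cite{BH}. Schiemanowski \cite{Sch}, whose terminology we use, applies the trace free Hessian to parallel forms to obtain closed and coclosed forms; proposition \ref{prop:potential} uses this device in dimension four. Gluing the Atiyah--Hitchin manifold into a Gibbons--Hawking space with the same orientation was proposed by Sen \cite{Sen} and carried out by Foscolo \cite{Foscolo} and by Schroers and Singer \cite{SS}. Near the ring our metric resembles the Ooguri--Vafa metric in \cite{GW}. Brendle and Kapouleas \cite{BK} glued Eguchi--Hanson spaces of opposite orientations and turned the resulting obstruction into a motion under Ricci flow. Slow motion of Gibbons--Hawking centres was studied by Ruback \cite{Ruback}, and we solve the Einstein equation modulo an obstruction as Biquard does in \cite{Biquard}.

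Ricci flat manifolds which do not split, although their tangent cone at infinity is $\R^2\times\R^4/\Z_2$, were found by Li \cite{Li}, Conlon and Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz}. Huang and Ozuch \cite[\S1.3]{HO} ask for such examples in dimension five, and theorem \ref{thm:existence} provides some. Theorem \ref{thm:failure} requires more, however. In the Calabi--Yau examples the ALE fibres grow along the singular set of the cone, and at their own scale the metric approaches a product. Our metric stays a definite distance from a product along the whole line.

\section{Gibbons--Hawking and Atiyah--Hitchin geometry}\label{sec:geometry}

We write $\Delta=\dv\nabla$, and $B_g=\delta_g+\frac12d\tr_g$ for the Bianchi operator. For functions and forms on $\R^3$, the symbols $\partial$, $*$, $\dv$ and $|\cdot|$ refer to the Euclidean metric.

\subsection{The Gibbons--Hawking ansatz}
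Fix $\eps>0$. Let $\theta$ be a connection on a principal $\R/4\pi\eps\Z$ bundle over an open subset of $\R^3$ and let $V$ be a positive function on the base. Set
$$g(V,\theta)=V|dx|^2+V^{-1}\theta^2,\qquad\omega_j=dx^j\wedge\theta+V*dx^j,$$
and let $J$ be the almost complex structure of $\omega_3$. The Kaluza--Klein formula gives $V\scal=-V^{-1}\sum\partial_j^2V+\frac12V^{-2}(|dV|^2-|d\theta|^2)$. Equivalently,
\begin{equation}\label{eq:scal}
V\scal=-\dv(D/V)-\tfrac12|D/V|^2,\qquad D=dV-*d\theta.
\end{equation}

Suppose that $d\theta=*dV$. Then the metric is hyperk\"ahler \cite{GH}. If $V-\eps/|x-p|$ is smooth near $p$, the metric extends smoothly to one point over $p$, called a \textit{centre}. The choice $\eps=1$, $V=1+1/|x|$ gives the Taub--NUT metric $g_{TN}$. The circle invariant anti-self-dual forms are $\alpha=a\wedge\theta-V*a$, where $a$ is a 1-form on the base. Since $d\alpha=da\wedge\theta-V^{-1}d(V^2*a)$, they satisfy
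\begin{equation}\label{eq:divcurl}
|\alpha|^2=2|a|^2,\qquad V|d\alpha|^2=|da|^2+|V^{-2}\dv(V^2a)|^2.
\end{equation}

\subsection{The Atiyah--Hitchin manifold}
Let $(X_{AH},g_{AH})$ be the moduli space of centred monopoles of charge two. It is a complete hyperk\"ahler 4-manifold with an isometric $\SO(3)$ action, and it retracts onto $\mathbb{RP}^2$. Its end has the following description \cite{AH,GM}, see also \cite[\S1.4]{SS}.

Let $(P_0,\theta_0)$ be the bundle with connection over $\R^3\setminus\{0\}$ with $d\theta_0=*d(4\eps/|x|)$. The rotations lift to an $\SO(3)$ action preserving $\theta_0$. The map $x\mapsto-x$ lifts to an involution $\iota$ which commutes with this action and satisfies $\iota^*\theta_0=-\theta_0$. After $g_{AH}$ is scaled by a fixed multiple of $\eps^2$, the end of $X_{AH}$ is equivariantly identified with $\{|x|>R_0\eps\}\subset P_0/\iota$, and
$$g_{AH}-g(1-4\eps/|x|,\theta_0)$$
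decays exponentially in $|x|/\eps$, together with all derivatives. The metric does not depend on the sign of $\theta_0$. We have chosen the sign for which $d\theta_0=-*dV$, and this is the reversal of orientation. We extend $|x|$ to an invariant function on $X_{AH}$ which is comparable to $\eps$ on the remaining compact set.

\subsection{The second variation}
For a compactly supported symmetric 2-tensor $h$ put
$$q_g(h)=\int|\nabla h|^2-2\langle\mathring Rh,h\rangle.$$
If $g$ is Ricci flat, this is the quadratic form of the Lichnerowicz Laplacian. On a hyperk\"ahler 4-manifold, oriented by its K\"ahler forms, we can write $h=fg+\sum_j\omega_j\circ\alpha_j$ with anti-self-dual $\alpha_j$. We normalize the product so that $|h|^2=4f^2+\sum|\alpha_j|^2$. The $\omega_j$ are parallel, so the Lichnerowicz Laplacian acts on the $\alpha_j$ as the Hodge Laplacian. Hence
\begin{equation}\label{eq:secondvar}
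q_g(h)=4\int|df|^2+2\sum_j\int|d\alpha_j|^2.
\end{equation}
For compactly supported anti-self-dual forms the Weitzenb\"ock formula gives
\begin{equation}\label{eq:weitz}
\int|\nabla\alpha|^2\leq2\int|d\alpha|^2+C\int|\Rm||\alpha|^2.
\end{equation}

\begin{lemma}\label{lemma:liouville}
Let $\alpha_1,\alpha_2,\alpha_3$ be closed anti-self-dual forms such that $(1+|x|)^{-1}\alpha_j\in L^2$.
\begin{enumerate}
\item On the Atiyah--Hitchin manifold they vanish.
\item On Taub--NUT space $\sum\omega_j\circ\alpha_j=\Hess\langle v,x\rangle$ for a unique $v\in\R^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\alpha$ be one of the forms. Both spaces have cubic volume growth and $|\Rm|\leq C|x|^{-3}$ on the end. The mean value inequality therefore gives $|\alpha|\leq C|x|^{-1/2}$. By the refined Kato inequality $|\nabla\alpha|^2\geq\frac32|d|\alpha||^2$ of \cite{Seaman}, the function $f=|\alpha|^{1/2}$ satisfies $\Delta f+C|x|^{-3}f\geq0$ where it is positive. For $|x|\geq R_1$, with $R_1$ large, $|x|^{-7/8}$ and $|x|^{-1/8}$ satisfy the strict opposite inequality.

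Choose $C_1$ with $f\leq C_1|x|^{-7/8}$ on $\{|x|=R_1\}$. For $t>0$ the quotient $f/(C_1|x|^{-7/8}+t|x|^{-1/8})$ tends to zero at infinity and has no positive interior maximum, so it is at most $1$. Thus $|\alpha|\leq C|x|^{-7/4}$ and $\alpha\in L^2$.

Hitchin \cite[\S4.2]{Hitchin} showed that the $L^2$ harmonic forms span a one dimensional space, both on Taub--NUT space and on the double cover of $X_{AH}$. In the second case the generator has nonzero integral over the central 2-sphere. It does not descend to $X_{AH}$, because $H^2(X_{AH},\R)=0$. This proves (1).

In (2) the tensors in question form a space of dimension three. The function $\langle v,x\rangle$ is harmonic, so its Hessian lies in the kernel of the Lichnerowicz Laplacian. This Hessian is trace free and decays like $|x|^{-2}$, so it corresponds to a triple of $L^2$ harmonic forms. It is nonzero for $v\neq0$, since Taub--NUT space is irreducible.
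\end{proof}

\section{A ring of centres and its approximate potential}\label{sec:ring}

From now on $N$ is a large even integer and
$$\eps=1/N,\qquad\tau=\eps^{1/3}.$$
Constants $c,C$ do not depend on $N$. We write $f\simeq f'$ for $cf\leq f'\leq Cf$, and $o(1)$ refers to $N\to\infty$.

Let $S$ be the unit circle in the plane $x^3=0$ and let $p_1=(1,0,0),p_2,\dots,p_N$ be equally spaced points on it. Define
$$H_0=\eps\sum_a\frac1{|x-p_a|},\qquad H=H_0+\frac{4\eps}{|x|},\qquad u_H=2\eps\sum_a|x-p_a|+8\eps|x|.$$
Let $\theta_H$ be a connection with $d\theta_H=*dH$, let $P$ be the total space with the $N$ centres added, and put $g_H=g(H,\theta_H)$. The function $|x-p_a|$ is smooth on $P$, and hence so is $u_H$.

\begin{prop}\label{prop:potential}
The tensors $k=g_H-\Hess u_H$ and $A=\frac12\mc L_{J\nabla u_H}g_H$ are trace free and divergence free, and $|A|=|k|$. The function $F=u_H-\frac12|\nabla u_H|^2$ satisfies $\Delta F=-|k|^2$. Moreover,
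$$\int_{2\tau\leq|x|\leq N}|k|^2H\,dx=8\pi+o(1).$$
\end{prop}
\begin{proof}
Write $u=u_H$. We have $\Delta u=H^{-1}\sum\partial_j^2u=4$ and $\Ric=0$, so $k$ is trace free and divergence free. All poles lie in the plane $x^3=0$, so $\partial_3u=2x^3H$ and
$$\omega_3(\nabla u,\cdot)=\partial_1u\,dx^2-\partial_2u\,dx^1+2x^3\theta.$$
Using $d\theta=*dH$ and $\partial_1^2u+\partial_2^2u=2H-2x^3\partial_3H$, one finds that the exterior derivative of this form is $2\omega_3$. This means $k(J\cdot,J\cdot)=-k$, and therefore $A=k(\cdot,J\cdot)$. Since $J$ is parallel, the claims about $A$ follow.

Next, $dF=k(\nabla u,\cdot)$ and so $\Delta F=\langle k,\Hess u\rangle=-|k|^2$. Put $b=\eps\sum p_a/|x-p_a|$. Then $\partial u=2(Hx-b)$ and $u=2(H|x|^2-2\langle x,b\rangle+H_0)$, which gives
$$F=2(H_0-|b|^2/H).$$
As $\sum p_a=0$, the function $F-2/|x|$ decays like $|x|^{-3}$, with derivatives. Hence the flux of $\partial F$ through $\{|x|=N\}$ is $-8\pi+o(1)$. On $\{|x|=2\tau\}$ the gradient $\partial F$ is bounded, so the flux there is $o(1)$.
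\end{proof}

We now describe the geometry near the ring. Let $d_S$ and $d_0$ be the Euclidean distances to $S$ and to the nearest $p_a$. Put
$$\mc T=\{d_S\leq\tfrac12\},\quad s=(d_S^2+\eps^2)^{1/2},\quad\Lambda=\log(1/s),\quad L=\eps\sum_{a\neq1}\frac1{|p_a-p_1|}\simeq\log N.$$

\begin{lemma}\label{lemma:ring}
On $\mc T\cap\{d_0\geq\eps/L\}$ we have $H\simeq\Lambda$ and, for $j\geq1$,
$$|\partial^jH|\leq C_j(1+\eps/d_0)d_0^{-j},\qquad|\partial^ju_H|\leq C_jd_0^{1-j}.$$
In the coordinates $x=p_a+\eps L^{-1}\xi$ we have, smoothly on compact subsets of Taub--NUT space,
$$L\eps^{-2}g_H\to g_{TN},\qquad L\eps^{-1}k\to-\tfrac4\pi\Hess\langle p_a,\xi\rangle.$$
Finally, $u_H(p_a)\to8/\pi$.
\end{lemma}
\begin{proof}
Let $p_a$ be nearest to $x\in\mc T$, and let $H'$ and $u'$ be obtained from $H$ and $u_H$ by omitting the term of $p_a$. The $l$-th neighbours of $p_a$ have distance $\simeq s+l\eps$ from $x$. Summing over $l$ gives $H'\simeq\Lambda$ and $|\partial^jH'|\leq C_js^{-j}$ for $j\geq1$. It also gives $|\partial u'|\leq C$, $|\partial^2u'|\leq C\Lambda$ and $|\partial^ju'|\leq C_js^{2-j}$ for $j\geq3$. This proves the first claim.

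In the coordinate $\xi$ we have $H/L=|\xi|^{-1}+H'/L$, and $H'/L\to1$ smoothly. This gives the convergence of the metrics. The mean of $\sin$ over $[0,\pi]$ is $2/\pi$, so $u'(p_a)\to8/\pi$ and $\partial u'(p_a)\to\frac4\pi p_a$. Thus $L\eps^{-1}(u_H-u_H(p_a))\to\frac4\pi\langle p_a,\xi\rangle$ smoothly, while $L\eps^{-1}g_H\to0$.
\end{proof}

\section{The approximate solution}\label{sec:approx}

\subsection{The slices}
Let $\mc D\subset\SO(3)$ be the dihedral group of rotations preserving $\{p_a\}$. The function $H_0$ is even and $H_0(0)=1$. Over $\{0<|x|<\frac12\}$ we may therefore identify $P$ with $P_0$ so that $\theta_H-\theta_0$ is the radial primitive of $*dH_0$, which vanishes to second order at $0$. There $\mc D$ preserves $\theta_H$ and $\iota$ reverses it. Since the base of $P$ is simply connected, these actions extend uniquely to $P$ with the same properties.

Put $m=1+4\eps$. Over $\{|x|\geq2\}$ let $\theta_\infty$ be $\theta_H$ minus the radial primitive of $*d(H-m/|x|)$ which vanishes at infinity. Both $H-m/|x|$ and $\theta_H-\theta_\infty$ decay like $|x|^{-3}$, and $u_H-2m|x|$ decays like $|x|^{-1}$, uniformly in $N$ and with derivatives. The metric $g(m/|x|,\theta_\infty)$ is the flat cone $\R^4/\Z_{N+4}$, on which $2m|x|$ is half the squared radius. The involution $\iota$ preserves the $\omega_j$ and reverses the circle action, so the quotient of this cone by $\iota$ is $\R^4/\Gamma$.

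Let $X$ be the union of $\{|x|\leq\tau\}\subset X_{AH}$ and $\{|x|\geq\tau\}\subset P/\iota$. The second piece contains $N/2$ centres, so $\chi(X)=N/2+1$. Both pieces have fundamental group $\Z_2$, so $b_1(X)=0$. Using radial cutoff functions, define $(V,\theta,u)$ by interpolating between
$$\begin{cases}(1-4\eps/|x|,\ \theta_0,\ 2)&\text{for }|x|\leq\tau,\\(H,\ \theta_H,\ u_H)&\text{for }2\tau\leq|x|\leq N,\\(m/|x|,\ \theta_\infty,\ 2m|x|)&\text{for }|x|\geq2N.\end{cases}$$
Let $g$ be $g(V,\theta)$ for $|x|\geq\tau$, let it be $g_{AH}$ for $|x|\leq\tau/2$, and interpolate in between. The two transition regions are
$$T_0=\{\tau/2\leq|x|\leq2\tau\},\qquad T_\infty=\{N\leq|x|\leq2N\}.$$
We extend the notation of proposition \ref{prop:potential} to $X$ by
$$Z=\nabla u,\quad\beta=JZ,\quad k=g-\Hess u,\quad A=\tfrac12\mc L_\beta g,\quad F=u-\tfrac12|Z|^2,$$
where $Z=\beta=0$ for $|x|\leq\tau$.

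Unless another measure is indicated, integrals over $X$, including those in $q_g$, are taken with respect to $d\mu=\vol_g/2\pi\eps$. The corresponding $L^2$ norm is $\|\cdot\|$. For functions of $x$ on $\{|x|\geq\tau\}$ we have $d\mu=V\,dx$.

The natural length scale in the base is $\rho=\max(d_0,\eps/L)$ on $\mc T$ and $\rho=|x|$ elsewhere. The length scale in $X$ is a smooth invariant function $r$ with
$$r\simeq\Lambda^{1/2}\rho\ \text{ on }\mc T,\qquad r\simeq|x|\ \text{ on }\{|x|\leq2\}\setminus\mc T,\qquad r=|x|^{1/2}\ \text{ for }|x|\geq2.$$
Note that $\rho\geq\eps/L$ and $r^2\geq c\eps^2/L$. For a tensor $T$ we write
$$T=O(f)\quad\text{if}\quad|\nabla^jT|\leq C_jr^{-j}f\ \text{ for all }j\geq0,$$
and we choose $r$ with $r=O(r)$.

By lemma \ref{lemma:ring} and the description of $g_{AH}$, every ball $B$ of radius $cr$ has uniformly bounded geometry at scale $r$, after unwinding the fibre if necessary. The fibres have length $4\pi\eps V^{-1/2}$. Hence
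\begin{equation}\label{eq:balls}
\Rm_g=O(r^{-2}),\qquad\mu(B)\geq cr^2\rho.
\end{equation}
In integrals of powers of $r$ and $\Lambda$ over $\mc T$ one may replace $d\mu$ by $\Lambda\,dx$. For the weight $\psi=r^{-1}(1+r)^{-2}$ this gives $\|\psi\|^2\leq CL$. On $T_0$ we have $r\simeq\eps^{1/3}$ and $\mu(T_0)\simeq\eps$. On $T_\infty$ we have $r\simeq\eps^{-1/2}$ and $\mu(T_\infty)\simeq\eps^{-2}$.

\begin{lemma}\label{lemma:slice}
\begin{enumerate}
\item On $\mc T$ we have $Z,\beta=O(\Lambda^{-1/2})$. Outside $\mc T$ we have $Z,\beta=O(r)$ and $k,A=O((1+r)^{-4})$.
\item The tensors $k$, $A$, $[Z,\beta]$, $dF$ and $r\Rm_g$ are $O(\psi)$. They vanish for $|x|\geq2N$, and so does $F$.
\item $\Ric_g$, $\tr A$, $\dv A$, $B_gk$ and $\Delta F+|A|^2$ vanish outside $T_0\cup T_\infty$. We have $\Ric_g=O(1)$ on $T_0$ and $\Ric_g=O(r^{-6})$ on $T_\infty$.
\item $\|A\|^2=8\pi+o(1)$, $\|\tr A\|\leq C\eps^{1/2}$ and $\int\scal_g=(32\pi+o(1))\eps$.
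\end{enumerate}
\end{lemma}
\begin{proof}
On $\mc T$ use lemma \ref{lemma:ring}. Near the origin $u-2=O(r^2)$, and on $T_0$ we have $g-g_H=O(\eps/\tau+\tau^2)=O(\tau^2)$. For $|x|\geq2$ the data $g$, $J$, $u$ agree with those of the flat cone up to relative errors $O(r^{-4})$. On the cone, $Z$ is the dilation field and $\beta$ is a Killing field commuting with it. Together with $dF=k(Z,\cdot)$ and proposition \ref{prop:potential}, this proves everything except the last formula.

For that we integrate \eqref{eq:scal} over $\{|x|\geq\tau\}$; the rest of $X$ contributes an exponentially small amount. The form $D$ is supported in $T_0\cup T_\infty$. It satisfies $|D|\leq C\tau$ on $T_0$ and $|D/V|\leq CN^{-3}$ on $T_\infty$, so $\int|D/V|^2dx\leq C\eps^{5/3}$. On $\{|x|=\tau\}$ we have $D=8\eps|x|^{-2}d|x|$, so the divergence term contributes $32\pi\eps/(1-4\eps/\tau)$.
\end{proof}

\subsection{The rotating metric}
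Let $\lambda\in[\eps^{1/2},2\eps^{1/2}]$ and put $\nu=\partial_y+\lambda\beta$ on $M=\R\times X$. We regard covariant tensors on $X$ as translation invariant tensors on $M$ which annihilate $\nu$. With this convention define
$$G_0=dy^2+g.$$
Thus $\nu$ is the unit normal of the slices and $\nabla dy=\lambda A$. The metric is complete, because $y$ and $r$ have bounded gradients.

For $|x|\geq2N$ the map $(y,z)\mapsto(y,e^{-\lambda yJ}z)$ is an isometry from $G_0$ to the flat metric of $\R\times\R^4/\Gamma$, and it turns translations into screw motions. An element $\gamma\in\mc D$ maps $(0,0,1)$ to $\pm(0,0,1)$ and $\beta$ to $\pm\beta$. Hence $(y,z)\mapsto(\pm y,\gamma z)$ defines an isometric action of $\mc D$.

All tensors on $M$ below are translation invariant. We integrate them over $X$, and their support is understood as a subset of $X$. Integration by parts is justified by passing to $(\R/\Z)\times X$. Let $\mc W^j$ be the space of such tensors for which
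$$\|T\|_j=\sum_{i\leq j}\|r^{i-1}\nabla^iT\|$$
is finite, where $\nabla$ is the connection of $G_0$. Cutting off with functions of $r$ shows that compactly supported tensors are dense.

\begin{lemma}\label{lemma:G0}
On $\{|x|\leq3N\}$ an estimate $T=O(f)$ with respect to $g$ implies the same estimate with respect to $G_0$. We have $\Rm_{G_0}=\Rm_g+O(\lambda\psi/r)$, and for every $j$
\begin{gather}
r^2\Ric_{G_0}=O(\eps^{2/3}),\qquad\|r^2\Ric_{G_0}\|_j\leq C_j\eps^{5/6},\label{eq:error}\\
\|T\|_{j+2}\leq C_j(\|r^2\nabla^*\nabla T\|_j+\|T\|_0),\label{eq:elliptic}\\
|T|\leq C\rho^{-1/2}\|T\|_3\leq C(L/\eps)^{1/2}\|T\|_3.\label{eq:sobolev}
\end{gather}
\end{lemma}
\begin{proof}
Up to contractions with $\lambda A=O(\lambda\psi)$, the derivatives of $G_0$ along the slices are those of $g$, and $\nabla_\nu$ is $\mc L_{\lambda\beta}$. Since $\lambda\beta=O(1)$ on $\{|x|\leq3N\}$, the first claim follows. The estimate for the curvature then follows from the Gauss, Codazzi and Riccati equations. They also give
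\begin{equation}\label{eq:ricci}
\begin{aligned}
\Ric_{G_0}(\nu,\nu)&=-\lambda^2(\beta(\tr A)+|A|^2),\\
\Ric_{G_0}(\nu,\cdot)|_{TX}&=\lambda(\dv A-d\tr A),\\
\Ric_{G_0}|_{TX}&=\Ric_g-\lambda^2(\mc L_\beta A-2A^2+(\tr A)A).
\end{aligned}
\end{equation}
By lemma \ref{lemma:slice}, the terms of order $0$ and $1$ in $\lambda$ are $O(1)$ on $T_0$, are $O(r^{-6})$ on $T_\infty$, and vanish elsewhere. The terms of order $2$ are $O(\eps\psi/r)$. These three contributions to $\|r^2\Ric_{G_0}\|_j$ are bounded by multiples of $\eps^{5/6}$, $\eps^{3/2}$ and $\eps L^{1/2}$. This proves \eqref{eq:error}, term by term.

The estimate \eqref{eq:elliptic} follows by commuting derivatives and integrating by parts, which uses only $\Rm=O(r^{-2})$ and $r=O(r)$.

Let $B\subset M$ be a ball of radius $cr$. The Sobolev inequality on its local cover bounds $|T|^2$ at the midpoint by the average of $C\sum_{i\leq3}r^{2i}|\nabla^iT|^2$ over $B$. Since $y$ varies by at most $Cr$ on $B$, the integral of this sum with respect to $\vol_{G_0}$ is at most $C\eps r^3\|T\|_3^2$. By \eqref{eq:balls}, $\vol B\geq c\eps r^3\rho$. This proves \eqref{eq:sobolev}.
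\end{proof}

\section{Analysis of the linearized equation}\label{sec:linear}

Fix $\delta=1/200$. Choose a cutoff function $0\leq\chi\leq1$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and let
$$\sigma=\chi(Ld_0/\eps)\,k.$$
This tensor is trace free and $\mc D$-invariant. On its support $r\simeq\eps L^{-1/2}$. Lemma \ref{lemma:ring} gives
\begin{equation}\label{eq:sigma}
\int\langle\sigma,k\rangle\simeq\|\sigma\|^2\simeq L^{-2},\qquad\|r\sigma\|_j\leq C_j\|\sigma\|.
\end{equation}
Let $\mc J=\frac12\nabla^*\nabla-\mathring R$, acting on symmetric 2-tensors on $(M,G_0)$.

\begin{thm}\label{thm:linear}
For every $\mc D$-invariant $f$ with $r^2f\in\mc W^6$ there is a unique pair $(h,t)$, with $h\in\mc W^8$ invariant under $\mc D$ and $t\in\R$, such that
$$\mc Jh=f+t\sigma,\qquad\int\langle h,\sigma\rangle=0.$$
It satisfies $\|h\|_8+\|tr^2\sigma\|_6\leq C\eps^{-2\delta}\|r^2f\|_6$.
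\end{thm}

The ring has codimension two in $\R^3$, so Hardy's inequality is not uniform there. We compensate with the weight
$$w=\min(s,\tfrac12)^{2\delta}\geq\eps^{2\delta},$$
which is constant outside $\mc T$.

\begin{lemma}\label{lemma:hardy}
\begin{enumerate}
\item If $f$ is supported in $\mc T\subset\R^3$, then $\int wd_0^{-2}f^2dx\leq C\int w|\partial f|^2dx$.
\item If $f$ has compact support in $X$, then $\int wr^{-2}f^2\leq C\int|df|^2$. In particular $\|T\|_0\leq C\eps^{-\delta}\|\nabla T\|$ for $T\in\mc W^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z$ is the position vector in a disc normal to $S$, then $\dv(s^{2\delta-2}z)\geq2\delta s^{2\delta-2}$. Integration by parts in each disc yields $\int ws^{-2}f^2dx\leq C\int w|\partial f|^2dx$. Where $d_0\geq\eps$ we have $d_0\simeq s$. On the disjoint balls $B_{2\eps}(p_a)$ we have $s\simeq\eps$, and the Hardy inequality of $\R^3$ bounds $\int d_0^{-2}f^2dx$ over each of them by $C\int(|\partial f|^2+\eps^{-2}f^2)dx$. This proves (1).

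For (2), let $\bar f$ be the root mean square of $f$ over the fibres, defined for $|x|\geq C\eps$. Then $\int|\partial\bar f|^2dx\leq C\int|df|^2$. Moreover $Vr^{-2}\leq C(d_0^{-2}+|x|^{-2})$. The Hardy inequality on the exterior of a ball controls $\int|x|^{-2}\bar f^2dx$. Applying (1) to a cutoff of $\bar f$ then controls $\int wd_0^{-2}\bar f^2dx$. The set $\{|x|\leq C\eps\}$ is a fixed compact part of $X_{AH}$ up to scale, and there we use the Poincar\'e inequality. The last claim follows from Kato's inequality.
\end{proof}

\begin{lemma}\label{lemma:AHcoercive}
If $h$ has compact support in $X_{AH}$, then $\int|x|^{-2}|h|^2\leq Cq_{g_{AH}}(h)$.
\end{lemma}
\begin{proof}
The statement is scale invariant, so let $\eps=1$. By \eqref{eq:secondvar} and Hardy's inequality it suffices to show $\int|x|^{-2}|\alpha|^2\leq C\int|d\alpha|^2$ for anti-self-dual forms. From \eqref{eq:weitz}, Hardy's inequality and $|\Rm|\leq C|x|^{-3}$ we get a compact set $K$ with
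$$\int|\nabla\alpha|^2+|x|^{-2}|\alpha|^2\leq C\int|d\alpha|^2+C\int_K|\alpha|^2.$$
If the claim failed, Rellich's theorem would produce a nonzero closed form contradicting lemma \ref{lemma:liouville}.
\end{proof}

\begin{lemma}\label{lemma:ringcoercive}
Let $h$ be $\mc D$-invariant, with compact support in $\{|x|\geq\eps^{1/2}\}\subset P/\iota$, and suppose $\int\langle h,\sigma\rangle=0$. Then $\int wr^{-2}|h|^2\leq Cq_{g_H}(h)$.
\end{lemma}
\begin{proof}
In this region $g-g_H=O(\eps^{1/2})$, and we use $g_H$ throughout the proof. By \eqref{eq:secondvar} and lemma \ref{lemma:hardy} we may assume that $h=\sum\omega_j\circ\alpha_j$ is trace free. For an anti-self-dual form write $\alpha=\alpha^0+\alpha^\perp$, where $\alpha^0=a\wedge\theta_H-H*a$ is the average over the circle action. This splitting commutes with $d$ and is orthogonal for all integrals below.

\smallskip\noindent\textit{Step 1: the necks.} We claim that for a large fixed $R$ and all large $N$,
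\begin{equation}\label{eq:neck}
\int wr^{-2}|\alpha|^2\leq C\int w|d\alpha|^2
\end{equation}
whenever $\alpha$ is compactly supported in one of the sets
$$\{\eps^{1/2}\leq|x|\leq1/R\},\qquad\{|x|\geq R\},\qquad\{d_0\geq R\eps/L,\ d_S\leq1/R\}.$$
On the first two $r^2|\Rm|\leq C(R^{-2}+\eps^{1/2})$, so \eqref{eq:weitz} and lemma \ref{lemma:hardy} apply.

On the third set, lemma \ref{lemma:ring} shows that $(1+\eps/d_0)/H\leq\kappa$, where $\kappa=C/\log R$. Hence $|\partial\log H|\leq C\kappa/d_0$, and the fibres have length at most $C\kappa r$. The Poincar\'e inequality on the fibres and \eqref{eq:weitz} give
$$\int r^{-2}|\alpha^\perp|^2\leq C\kappa^2\int(|\nabla\alpha^\perp|^2+r^{-2}|\alpha^\perp|^2)\leq C\kappa^2\int(|d\alpha^\perp|^2+r^{-2}|\alpha^\perp|^2).$$
We apply this to $w^{1/2}\alpha^\perp$ and use $|d\log w|\leq C/r$. For small $\kappa$ this yields \eqref{eq:neck} for $\alpha^\perp$.

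The function $w$ is a Muckenhoupt $A_2$ weight on $\R^3$, uniformly in $N$, since it is comparable to a truncation of $d_S^{2\delta}$. The Riesz transforms are bounded on $L^2$ with an $A_2$ weight \cite{CF}. Together with lemma \ref{lemma:hardy} and \eqref{eq:divcurl} this gives
$$\int wd_0^{-2}|a|^2dx\leq C\int w(|da|^2+|\dv a|^2)dx\leq C\int w|d\alpha^0|^2+C\kappa^2\int wd_0^{-2}|a|^2dx.$$
Since $r^{-2}H\simeq d_0^{-2}$, we obtain \eqref{eq:neck} for $\alpha^0$.

A partition of unity now shows that
\begin{equation}\label{eq:garding}
\int wr^{-2}|h|^2\leq Cq_{g_H}(h)+C\int_{K_1\cup K_2}wr^{-2}|h|^2,
\end{equation}
where $K_1=\{d_S\geq\frac1{2R},\ \frac1{2R}\leq|x|\leq2R\}$ and $K_2=\{d_0\leq2R\eps/L\}$. Suppose the lemma fails. Then along a sequence $N\to\infty$ there are tensors with $\int wr^{-2}|h|^2=1$ and $q_{g_H}(h)\to0$. We show that the last term of \eqref{eq:garding} tends to zero along a subsequence, which is a contradiction.

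\smallskip\noindent\textit{Step 2: the set $K_1$.} Let $\alpha$ be one of the $\alpha_j$. Over compact subsets of $\R^3\setminus(S\cup\{0\})$ the form $\nabla\alpha$ is bounded in $L^2$ by \eqref{eq:weitz}. The fibres shrink, so $\alpha^\perp\to0$ in $L^2$ there. The functions $H$ converge to the potential $H_\infty$ of the uniform measure on $S$. A subsequence of the forms $a$ converges locally in $L^2$. By \eqref{eq:divcurl} and Fatou's lemma the limit satisfies
$$da=0,\qquad\dv(H_\infty^2a)=0,\qquad\int_{\mc T}d_S^{2\delta-2}|a|^2dx+\int_{\R^3}|x|^{-2}|a|^2dx<\infty.$$

Let $\chi_t$ cut off at distance $t$ from $S$, at distance $t$ from $0$, and at $|x|=1/t$. We have $H_\infty\simeq\log(1/d_S)$ near $S$ and $H_\infty\simeq1/|x|$ at infinity. By the Cauchy--Schwarz inequality the three parts of $\int H_\infty^2|a||\partial\chi_t|dx$ are at most $Ct^{1-\delta}\log^2t$, $Ct^{3/2}$ and $Ct^{1/2}$.

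The first two bounds show that $da=0$ holds weakly on all of $\R^3$, so $a=d\phi$. Testing the second equation with $\chi_t\arctan\phi$ and letting $t\to0$ gives $\int H_\infty^2|a|^2(1+\phi^2)^{-1}dx=0$. Hence $a=0$.

\smallskip\noindent\textit{Step 3: the set $K_2$.} The group $\mc D$ permutes the centres transitively, so they contribute equally. On $\{d_0\leq\eps\}$ the weight $w$ is comparable to a constant. Moreover $\int r^{-2}|\alpha|^2$ and $\int|d\alpha|^2$ scale in the same way. We rescale around $p_1$ as in lemma \ref{lemma:ring} and multiply $h$ by the constant which compensates for these factors.

This gives tensors on exhausting subsets of Taub--NUT space with $\int(1+|\xi|)^{-2}|h|^2\leq C$ and $\int|d\alpha_j|^2\to0$. Their squared $L^2$ norm over $\{|\xi|\leq2R\}$ is comparable to the integral over $K_2$ in \eqref{eq:garding}. A subsequence converges locally in $L^2$, and by lemma \ref{lemma:liouville} the limit is $\Hess\langle v,\xi\rangle$. Invariance under the half turn about $p_1$ forces $v\in\R p_1$. By lemma \ref{lemma:ring} the orthogonality to $\sigma$ becomes
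$$\int\chi(|\xi|)\big\langle\Hess\langle v,\xi\rangle,\Hess\langle p_1,\xi\rangle\big\rangle=0.$$
Therefore $v=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:linear}]
Let $h$ be compactly supported, $\mc D$-invariant and orthogonal to $\sigma$, and let $h'$ be its restriction to $TX$. Choose functions $\chi_1,\chi_2$ of $|x|$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $|x|\leq\eps^{1/2}$, $\chi_2=1$ for $|x|\geq\eps^{2/5}$ and $|d\chi_i|\leq C/(Lr)$. Then
$$q_g(h')=q_g(\chi_1h')+q_g(\chi_2h')-\int(|d\chi_1|^2+|d\chi_2|^2)|h'|^2.$$
On the support of $\chi_1$ we have $g=g_{AH}$, and on that of $\chi_2$ we have $g-g_H=O(\eps^{1/2})$. Since $w\simeq1$ on the support of $d\chi_i$, the two preceding lemmas give
$$q_g(h')\geq c\int wr^{-2}|h'|^2-C\eps^{1/2}\|h\|_1^2.$$

In $q_{G_0}(h)$ we drop the nonnegative term $|\nabla_\nu h|^2$. By lemma \ref{lemma:G0}, what remains is, up to an error of at most $C\lambda\|h\|_1^2$, the sum of $q_g(h')$ and the Dirichlet integrals over $X$ of the other components of $h$. These are controlled by lemma \ref{lemma:hardy}. Thus
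$$q_{G_0}(h)\geq c\eps^{2\delta}\|h\|_0^2-C\eps^{1/2}\|h\|_1^2.$$
We also have $\|\nabla h\|^2\leq q_{G_0}(h)+C\|h\|_0^2$. Therefore $q_{G_0}(h)\geq c\eps^{2\delta}\|h\|_1^2$ for large $N$.

The Lax--Milgram theorem, applied to the $\mc D$-invariant tensors in $\mc W^1$ orthogonal to $\sigma$, gives a unique solution $(h,t)$, with $\|h\|_1\leq C\eps^{-2\delta}\|rf\|$. Testing the equation with $\sigma$ and using \eqref{eq:sigma} gives $\|tr^2\sigma\|_6\leq C(\|h\|_1+\|rf\|)$. The remaining derivatives are estimated by \eqref{eq:elliptic}.
\end{proof}

\section{The gauged equation and its obstruction}\label{sec:nonlinear}

\begin{thm}\label{thm:solution}
For large $N$ there are $\lambda$ with $\lambda^2=(2+o(1))\eps$ and a smooth tensor $h$ with $\|h\|_8\leq\eps^{4/5}$, such that $G=G_0+h$ is Ricci flat.
\end{thm}

By \eqref{eq:sobolev}, the bound $\|h\|_8\leq\eps^{4/5}$ implies
\begin{equation}\label{eq:small}
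r^i|\nabla^ih|\leq C\eps^{4/5}\rho^{-1/2}\leq\eps^{1/4}\qquad\text{for }i\leq5.
\end{equation}
In particular the norms $\|\cdot\|_j$ of $G$ and $G_0$ are uniformly equivalent for $j\leq5$. We write $d\mu_G$ for the measure on $X$ obtained from $\vol_G/2\pi\eps$ by integrating over $0\leq y\leq1$.

\begin{lemma}\label{lemma:fixed}
For every $\lambda\in[\eps^{1/2},2\eps^{1/2}]$ there is a unique pair $(h,t)$, with $h$ invariant under $\mc D$, orthogonal to $\sigma$ and $\|h\|_8\leq\eps^{4/5}$, such that $G=G_0+h$ satisfies
\begin{equation}\label{eq:gauged}
\Ric_G+\delta_G^*W=t\sigma,\qquad W=B_{G_0}h.
\end{equation}
The metric $G$ is smooth, and it depends continuously on $\lambda$ in $C^2_{\mathrm{loc}}$.
\end{lemma}
\begin{proof}
The left hand side is $\Ric_{G_0}+\mc Jh+\mc N(h)$. Here $\mc N(h)$ consists of contractions of $\Ric_{G_0}\otimes h$, $h\otimes\nabla^2h$, $\nabla h\otimes\nabla h$ and $\Rm\otimes h\otimes h$, with coefficients depending smoothly on $h$. After six differentiations, at most one factor $h$ in each term carries more than four derivatives. By \eqref{eq:error}, \eqref{eq:sobolev} and \eqref{eq:small} we have, on the ball $\|h\|_8\leq\eps^{4/5}$,
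$$\|r^2(\mc N(h)-\mc N(\tilde h))\|_6\leq C\eps^{1/4}\|h-\tilde h\|_8.$$
Since $2\delta<\frac14$ and $\frac56-2\delta>\frac45$, theorem \ref{thm:linear} with $f=-\Ric_{G_0}-\mc N(h)$ defines a contraction of this ball. The fixed point is smooth, because \eqref{eq:gauged} is elliptic.

If $\lambda_i\to\lambda$, a subsequence of the solutions converges in $C^2_{\mathrm{loc}}$ to a solution for $\lambda$. By Fatou's lemma the limit lies in the ball, so uniqueness gives continuity.
\end{proof}

To detect $t$ we test the equation with the dilation of the ring. On $M$ this is the compactly supported tensor
$$K=g-\tfrac12\mc L_ZG_0=k+\lambda\,dy\cdot[Z,\beta]^\flat,$$
where the dot is the symmetric product. Near the ring $K$ is large, but there it differs from $g$ by a Lie derivative. Let $Y$ be the product of $Z$ with a cutoff function which equals $1$ for $d_S\leq\frac14$ and $0$ for $d_S\geq\frac13$. Then
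$$K_0=K+\tfrac12\mc L_YG_0=g-\tfrac12\mc L_{Z-Y}G_0$$
has compact support, and $K_0=O(1)$ because $Z-Y=O(r)$. With $\Ein_G=\Ric_G-\frac12\scal_GG$ and $G$ as in lemma \ref{lemma:fixed}, we define the \textit{obstruction}
$$\mc P(\lambda)=\int\langle\Ein_G,K_0\rangle_G\,d\mu_G.$$

\begin{lemma}\label{lemma:expansion}
$\mc P(\lambda)=16\pi\lambda^2-32\pi\eps+o(\eps)$, uniformly in $\lambda$.
\end{lemma}
\begin{proof}
Define $\mc E(G)$ by $\langle\mc E(G),T\rangle_{G_0}d\mu=\langle\Ein_G,T\rangle_Gd\mu_G$ for all $T$. Up to sign this is the gradient of the total scalar curvature, so its linearization $\mc E'$ at $G_0$ is formally self-adjoint. Since $K_0$ is bounded,
$$\Big|\mc P(\lambda)-\int\langle\Ein_{G_0},K_0\rangle-\int\langle h,\mc E'K_0\rangle\Big|\leq C\|h\|_2^2\leq C\eps^{8/5}.$$

Let $\Ric'$ be the linearized Ricci operator at $G_0$. Then $|\mc E'K_0|\leq C(|\Ric'K_0|+|\Ric_{G_0}|)$, and $\Ric'(\mc L_{Z-Y}G_0)=\mc L_{Z-Y}\Ric_{G_0}$. To estimate $\Ric'g$, consider the metrics $dy^2+a^2g$ for constant $a>0$. In the coordinate $y/a$, this is $a^2$ times the metric $G_0$ with parameter $a\lambda$. Differentiating at $a=1$ shows that $\Ric'g$ is a linear combination, with constant coefficients, of the terms in \eqref{eq:ricci}. As \eqref{eq:error} holds term by term, $\|r\,\mc E'K_0\|\leq C\eps^{5/6}$. Hence $|\int\langle h,\mc E'K_0\rangle|\leq C\eps^{4/5+5/6}$.

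Finally, $\Ein_{G_0}$ is divergence free and compactly supported. Using \eqref{eq:ricci} and $\dv\beta=\tr A$, we get
\begin{align*}
\int\langle\Ein_{G_0},K_0\rangle&=\int\langle\Ein_{G_0},g\rangle=-\int\big(\scal_{G_0}+\Ric_{G_0}(\nu,\nu)\big)\\
&=2\lambda^2\int\big(|A|^2-(\tr A)^2\big)-\int\scal_g.
\end{align*}
Now apply lemma \ref{lemma:slice} (4).
\end{proof}

\begin{lemma}\label{lemma:vanishing}
If $\mc P(\lambda)=0$, then $t=0$ and $W=0$.
\end{lemma}
\begin{proof}
Applying $2B_G$ to \eqref{eq:gauged} gives $\nabla^*\nabla W-\Ric_G(W)=2tB_G\sigma$, with the connection of $G$. We pair this with $W\in\mc W^1$. Since $r^2|\Ric_G|\leq C\eps^{1/4}$, lemma \ref{lemma:hardy} absorbs the Ricci term and yields
\begin{equation}\label{eq:W}
\|W\|_0\leq C\eps^{-\delta}|t|\,\|\sigma\|.
\end{equation}

Put $\hat K=K_0-\frac12\mc L_YG=K-\frac12\mc L_Yh$. The tensor $\Ein_G$ is divergence free, so $\int\langle\Ein_G,\hat K\rangle_Gd\mu_G=\mc P(\lambda)=0$. Pairing \eqref{eq:gauged} with $\hat K-\frac12(\tr_G\hat K)G$ therefore gives
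\begin{equation}\label{eq:pairing}
\int\langle W,B_G\hat K\rangle_G\,d\mu_G=t\int\big\langle\sigma,\hat K-\tfrac12(\tr_G\hat K)G\big\rangle_G\,d\mu_G.
\end{equation}
For $h=0$ the integral on the right would be $\int\langle\sigma,k\rangle\simeq L^{-2}$. We have $\|K\|\leq CL^{1/2}$, and $\|\mc L_Yh\|\leq C\|h\|_1$ because $Y=O(1)$. By \eqref{eq:small}, $h$ changes the integral by at most $C\eps^{1/4}$. So it is at least $cL^{-2}$.

For the left hand side we estimate $\|rB_G\hat K\|$. By lemma \ref{lemma:slice}, $B_{G_0}K=B_gk+O(\lambda\psi/r)$. The form $rB_gk$ is $O(1)$ on $T_0$, is $O(r^{-4})$ on $T_\infty$, and vanishes elsewhere. Since $K=O(r^{-1})$ and $Y=O(1)$, the terms containing $h$ contribute at most $C\|h\|_2$. Altogether $\|rB_G\hat K\|\leq C(\eps L)^{1/2}$.

Now \eqref{eq:W} and \eqref{eq:pairing} give $|t|L^{-2}\leq C\eps^{1/2-\delta}|t|$. For large $N$ this forces $t=0$, and then $W=0$.
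\end{proof}

\begin{proof}[Proof of theorem \ref{thm:solution}]
The function $\mc P$ is continuous. By lemma \ref{lemma:expansion} it is negative at $\lambda=\eps^{1/2}$ and positive at $\lambda=2\eps^{1/2}$, and each of its zeros satisfies $\lambda^2=(2+o(1))\eps$. At a zero, lemma \ref{lemma:vanishing} reduces \eqref{eq:gauged} to $\Ric_G=0$.
\end{proof}

\section{Proofs of theorems \ref{thm:failure}, \ref{thm:existence} and \ref{thm:energy}}\label{sec:proofs}

In this section $G$ is the metric of theorem \ref{thm:solution}, and $\nabla$, $\Delta$, $\Rm$ refer to it. We first replace $y$ by a harmonic function.

\begin{lemma}\label{lemma:harmonic}
There is a function $v$ on $X$ with $\|dv\|_4\leq C\eps^{4/5-\delta}$, such that $y+v$ is harmonic. The form $U=d(y+v)$ satisfies $1-o(1)\leq|U|\leq1$, and $\zeta=\nabla U-\lambda A$ satisfies
$$\|\zeta\|+\|r\nabla\zeta\|\leq C\eps^{4/5-\delta},\qquad r|\zeta|\leq C\eps^{1/4}.$$
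\end{lemma}
\begin{proof}
The tensor $\nabla dy-\lambda A$ is linear in the first derivatives of $h$. By lemma \ref{lemma:slice} it follows that $\|r\Delta y\|_3\leq C(\lambda\eps^{1/2}+\|h\|_8)\leq C\eps^{4/5}$. Since $G$ is Ricci flat, $\nabla^*\nabla dy=-d\Delta y$. Lemma \ref{lemma:hardy} and the Lax--Milgram theorem give a 1-form $\eta\in\mc W^1$ with $\nabla^*\nabla(dy+\eta)=0$ and $\|\nabla\eta\|\leq C\|\Delta y\|$. As in \eqref{eq:elliptic} we obtain $\|\eta\|_4\leq C\eps^{4/5-\delta}$.

Put $U=dy+\eta$. The function $d^*U$ is harmonic and square integrable, so it vanishes. Then $d^*d\eta=0$, and pairing with $\eta$ gives $d\eta=0$. By translation invariance $\eta(\partial_y)$ is constant. On the end $|\partial_y|\leq Cr$, and $r^{-1}\eta$ is square integrable whereas $r^{-2}$ is not. So this constant is zero. Since $b_1(X)=0$, we get $\eta=dv$.

The lower bound for $|U|$ and the estimates for $\zeta$ follow from \eqref{eq:sobolev} and \eqref{eq:small}. The function $|U|^2$ is subharmonic and tends to $1$ as $r\to\infty$. Hence $|U|\leq1$.
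\end{proof}

\begin{proof}[Proof of theorem \ref{thm:existence}]
The metric $G$ is complete and translation invariant by construction. On the end $\rho=r^2$, and $r$ is a constant multiple of the distance from the axis, so (2) follows from \eqref{eq:small}.

Let $U'$ be a parallel 1-form. Near the centres the rescaled curvature of $G$ is close to that of $\R\times$Taub--NUT, so $G$ is not flat. Since Ricci flat 3-manifolds are flat, the parallel 1-forms span a space of dimension at most one. Thus $U'$ is translation invariant.

On the end $|\nabla^{G_0}U'|\leq C|\nabla^{G_0}h|$, which is square integrable. We lift a slice to the exterior of a ball in $\R^4$. By Hardy's inequality $U'$ differs there from a constant form by a form in $rL^2$. The constant form is invariant under $\Gamma$, so it is a multiple $a\,dy$. Then $U'-aU$ lies in $\mc W^1$ and in the kernel of $\nabla^*\nabla$, which gives $U'=aU$. But $\|\nabla U\|\geq\lambda\|A\|-\|\zeta\|>0$ for large $N$. Hence $a=0$.
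\end{proof}

\begin{proof}[Proof of theorem \ref{thm:energy}]
For a translation invariant function $f$ write
$$I(f)=\int_{[0,1]\times X}f\vol_G=2\pi\eps\int f\,d\mu_G,$$
so that $e=I(|\Rm|^2)$.

\smallskip\noindent\textit{Step 1: the Gauss--Bonnet formula.} The hypersurface $\Sigma=\{y+v=0\}$ is a graph over $X$. By the coarea formula, $\int_\Sigma f\vol_\Sigma=I(|U|f)$. On the end $|dv|+r|\nabla dv|\leq Cr^{-1}$ by \eqref{eq:sobolev}. Thus the parts $\Sigma\cap\{R/2\leq r\leq2R\}$, rescaled by $1/R$, converge in $C^2$ to an annulus in $\{0\}\times\R^4/\Gamma$ as $R\to\infty$. The Gauss--Bonnet formula gives
$$\int_\Sigma\big(|\Rm_\Sigma|^2-4|\Ric_\Sigma|^2+\scal_\Sigma^2\big)\vol_\Sigma=32\pi^2(\chi(X)-1/|\Gamma|).$$

The components of $\Rm$ with an index normal to $\Sigma$ are bounded by $C|\nabla^2U|$, and the second fundamental form is bounded by $C|\nabla U|$. We also have $\Ric=0$ and $|\Rm|+|\nabla U|^2\leq Cr^{-2}$. By the Gauss equation the integrand therefore differs from $|\Rm|^2$ by at most $C(|\nabla^2U|^2+r^{-2}|\nabla U|^2)$. Recall that $A=O(\Lambda^{-1/2}r^{-1})$ on $\mc T$ and that $r^2\geq c\eps^2/L$. Lemma \ref{lemma:harmonic} gives
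$$I(|\nabla^2U|^2+r^{-2}|\nabla U|^2)\leq C\eps^2\Big(1+\int_{\mc T}\Lambda^{-2}\rho^{-4}dx\Big)+CL\eps^{3/5-2\delta}.$$
In the integral, the $N$ balls $\{d_0\leq\eps\}$ contribute at most $C\eps^{-2}L^{-1}$ and the rest of $\mc T$ at most $C\eps^{-2}L^{-2}$. Hence
\begin{equation}\label{eq:GBslice}
I(|U||\Rm|^2)=32\pi^2(\chi(X)-1/|\Gamma|)+o(1).
\end{equation}
In particular $e=(16\pi^2+o(1))N$.

\smallskip\noindent\textit{Step 2: the length of $U$.} We compare $1-|U|^2$ with $2\lambda^2F$. First,
\begin{equation}\label{eq:F}
\|r(\Delta F+|A|_g^2)\|\leq C\eps^{1/2}.
\end{equation}
Indeed, $\Delta_gF+|A|_g^2$ is $O(1)$ on $T_0$, is $O(r^{-4})$ on $T_\infty$, and vanishes elsewhere. The difference $(\Delta_{G_0}-\Delta_g)F=\lambda^2(\beta(\beta F)+(\tr A)\beta F)$ is $O(\eps r^{-2})$ and is supported in $\{r\leq C\eps^{-1/2}\}$. Passing from $G_0$ to $G$ contributes at most $C\|h\|_1$, because $dF=O(r^{-1})$. These bounds give \eqref{eq:F}.

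Let $\phi=1-|U|^2-2\lambda^2F$, which lies in $\mc W^1$. From $\Delta|U|^2=2|\nabla U|^2$, \eqref{eq:F} and lemma \ref{lemma:harmonic} we get $\|r\Delta\phi\|\leq C\eps^{1/4+4/5-\delta}$. Integration by parts and lemma \ref{lemma:hardy} give $\|\phi\|_0\leq C\eps^{21/20-3\delta}$. Moreover $\|r|\Rm|^2\|\leq C\|r^{-3}\|\leq CL^{3/2}\eps^{-2}$. Therefore
\begin{equation}\label{eq:phi}
I(|\phi||\Rm|^2)\leq CL^{3/2}\eps^{1/20-3\delta}=o(1).
\end{equation}

\smallskip\noindent\textit{Step 3: conclusion.} The function $F$ is uniformly bounded. On $\{d_S\leq\eps^{1/2}\}$ we have $|Z|^2\leq C/L$, so $F=8/\pi+o(1)$ there by lemma \ref{lemma:ring}.

The complement of this set contributes at most $C$ to $e$. For $|x|\leq2$ this follows from $|\Rm|\leq Cr^{-2}$, since the integral of $r^{-4}$ over this part is at most $C/\eps$. For $|x|\geq2$ it follows from $\Rm_{G_0}=O(r^{-4})$ and $\|h\|_2\leq1$. Thus
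$$\lambda^2I(F|\Rm|^2)=2\eps\cdot\frac8\pi\cdot16\pi^2N+o(1)=256\pi+o(1).$$
Since $1-|U|=(2\lambda^2F+\phi)/(1+|U|)$ and $|U|\to1$ uniformly, \eqref{eq:phi} shows that $I((1-|U|)|\Rm|^2)=256\pi+o(1)$. Adding this to \eqref{eq:GBslice} proves the theorem.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:failure}]
Since $2<8/\pi<3$, theorem \ref{thm:energy} allows us to fix $N$ such that $e\notin32\pi^2(\Z-1/|\Gamma|)$. Constants may now depend on $N$. Let first $n=5$, and consider the sequence $(M,i^{-2}G,z_0)$ for a fixed point $z_0$.

Let $\Psi:M\to\R\times\R^4/\Gamma$ be the identification of theorem \ref{thm:existence} on the end, and $(y,z)\mapsto(y,0)$ elsewhere. We claim that for every $\kappa>0$
\begin{equation}\label{eq:GH}
(1+\kappa)^{-1}d(\Psi z,\Psi z')-C_\kappa\leq d_G(z,z')\leq(1+\kappa)\,d(\Psi z,\Psi z')+C_\kappa.
\end{equation}
Choose $R$ such that $\Psi$ distorts lengths by a factor at most $1+\kappa$ on $\{r\geq R\}$. A segment in $\R\times\R^4$ can be moved out of the tube $\{r\leq R\}$ by a bounded translation perpendicular to the axis and to both endpoints. This gives the upper bound. For the lower bound, cut a curve in $M$ at its first and last points in $\{r\leq R\}$, if there are any. Since $|U|\leq1$ and $v$ is bounded on this set, the middle part has length at least the change of $y$ minus a constant. This proves \eqref{eq:GH}.

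Hence the maps $i^{-1}\Psi$ exhibit $\R\times\R^4/\Gamma$ as the pointed Gromov--Hausdorff limit. The manifold $M$ has Euclidean volume growth, so the sequence is noncollapsed. For the metric $i^{-2}G$ the measure $|\Rm|^2\vol$ is $i^{-1}$ times that of $G$. Its push-forward under $i^{-1}\Psi$ therefore projects to exactly $e\,dy$ on the axis. Since $e$ is finite, its mass per unit length outside any fixed tube around the axis tends to zero. This proves (1) and (3).

Now consider a pointed limit of $(M,a_i^2G,z_i)$ for arbitrary $a_i>0$ and $z_i\in M$. The function $r$ is Lipschitz and $|\Rm|\leq Cr^{-2}$, so the limit is flat if $a_ir(z_i)\to\infty$. Otherwise, along a subsequence, $a_i$ is bounded and $z_i$ stays at bounded rescaled distance from a translate of $z_0$. The limit is then either the flat cone or a rescaling of $(M,G)$. By theorem \ref{thm:existence} the latter does not split off a line. This proves (2).

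For $n>5$ take the product with $\R^{n-5}$. The only non-flat limits are rescalings of $M\times\R^{n-5}$, on which the parallel 1-forms span a space of dimension $n-5$.
\end{proof}

\end{document}
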